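\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\DMod}{D-Mod}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Dol}{\mathrm{Dol}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Hod}{\mathrm{Hod}}
\newcommand{\CC}{\mathbb{C}}
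\newcommand{\LL}{\mathbb{L}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Ww}{\mathcal{W}}
\newcommand{\db}{\bar\partial}
\newcommand{\RHom}{R\mathcal{H}om}

\begin{document}

\title{(BBB)-branes and holonomic D-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kapustin and Witten predict that S-duality sends (BBB)-branes on a Hitchin moduli space to Lagrangian branes, and hence to holonomic $D$-modules. We prove this holonomicity for $PGL_r$, in every degree prime to $r$ and for every curve of genus at least two. It holds for each algebraic hyperholomorphic bundle of moderate growth on a smooth hyperk\"ahler subvariety of the de Rham moduli space, and it fails without the growth condition.

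We also show that these branes have finite dimensional coherent cohomology, and that they are generated by the integral branes of Franco and Hanson, taken over all powers of the curve. The proof attaches to a brane a deformation quantization module on the cotangent bundle of the Hitchin base. This module is shown to be holonomic by a quaternionic vanishing theorem with coefficients in a Fock space.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}

Let $X$ be a smooth projective complex curve and $G$ a reductive group. The de Rham geometric Langlands correspondence, now a theorem \cite{GLC}, is an equivalence
\begin{equation}\label{eq GLC}
\LL : \DMod(\Bun_{{}^LG}(X)) \xrightarrow{\ \cong\ } \mathrm{IndCoh}_{\mathrm{Nilp}}(\Loc_G(X)).
\end{equation}
Kapustin and Witten \cite{KW} interpret it as a mirror symmetry between hyperk\"ahler moduli spaces, and their interpretation predicts more than \eqref{eq GLC} states. A \emph{(BBB)-brane} is a hyperholomorphic bundle on a hyperk\"ahler submanifold. Its mirror is expected to be supported on a holomorphic Lagrangian. The $D$-module corresponding to a (BBB)-brane should therefore be \emph{holonomic}. This prediction lies behind Gaiotto's study of boundary conditions \cite{Gai}, the categories of (BBB)-branes defined by Franco--Hanson \cite{FH} and Chen--Franco \cite{CF}, and Hanson's twistor geometric Langlands conjecture \cite{Ha}.

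The evidence consists of examples, in which a particular brane is constructed and its transform is computed, usually over an open part of the Hitchin base \cite{Hi3, FJ, HH, GOP}. Statements about arbitrary branes come from the abelian case. For $G=\mathbb{G}_m$ and genus one, (BBB)-branes are doubly periodic instantons, and the Nahm transform takes those of finite energy to harmonic bundles, by Biquard--Jardim and Mochizuki \cite{BJ, Mo}. For abelian varieties, Schnell \cite{Sc} conjectured that holonomicity can be recognised from the hyperk\"ahler geometry of the Fourier--Mukai transform. We know of no earlier result for a non-abelian group that deduces holonomicity from the hyperholomorphic condition.

\subsection{Summary of the paper}

Let $X$ have genus at least two, let $G=PGL_r$ with $r\geq2$, and fix $d$ prime to $r$. Let $M$ be Hitchin's hyperk\"ahler moduli space of rank $r$, degree $d$ and fixed determinant. In its complex structure $J$ it is a smooth variety $\Mm_{\dR}$. There is a finite \'etale map
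\[
\varpi:\Mm_{\dR}\longrightarrow \Loc_G^d(X)
\]
onto the component of $\Loc_G(X)$ of degree $d$.

\medskip\noindent
\textbf{Definition A.} \textit{(Definition \ref{de moderate}). A \emph{moderate (BBB)-brane} $(N,B)$ consists of a smooth closed connected subvariety $N\subset\Mm_{\dR}$ that is a hyperk\"ahler submanifold, and an algebraic vector bundle $B$ on $N$ with a hyperholomorphic Hermitian metric of moderate growth.}

\medskip
Moderate growth has its usual meaning: the metric and its inverse have poles of finite order at infinity. Examples include points, Wilson bundles, the tangent bundle and twisted Dirac--Higgs bundles. Every circle-equivariant (BBB)-brane with bounded moment map is moderate, and in particular algebraic (Proposition \ref{pr examples}). Our main result is the following.

\medskip\noindent
\textbf{Theorem B.} \textit{(Theorem \ref{th main}). For every moderate (BBB)-brane $(N,B)$, the Langlands dual $\LL^{-1}(\varpi_*B)$ is a holonomic complex of $D$-modules on $\Bun_{SL_r}(X)$.}

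\medskip
A growth condition is needed. Powers of the determinant line bundle are algebraic and hyperholomorphic, but their duals are not holonomic (Proposition \ref{pr sharp}).

Franco and Hanson \cite{FH} generalise the Dirac--Higgs bundle by integrating the universal family over $X$ against a coefficient object. They call the results \emph{integral branes}. We allow integration over any power $X^s$, against any holonomic $D$-module. The next result says that this construction accounts for all moderate branes.

\medskip\noindent
\textbf{Theorem C.} \textit{(Theorem \ref{th main}). For every moderate (BBB)-brane $(N,B)$, the sheaf $\varpi_*B$ is obtained from finitely many integral branes by shifts, cones and direct summands.}

\medskip
Both are deduced from a finiteness theorem on the non-compact variety $N$. The proofs of Theorems C and D do not use the equivalence \eqref{eq GLC}.

\medskip\noindent
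\textbf{Theorem D.} \textit{(Theorem \ref{th finite}). For every moderate (BBB)-brane $(N,B)$, the algebraic coherent cohomology $H^\bullet(N,B)$ is finite dimensional.}

\medskip
The idea is as follows. The Hitchin map does not extend holomorphically to the moduli space of $\lambda$-connections. It does have a smooth extension $H$ with $\db H$ divisible by $\lambda=\kappa^2$. Conjugating $\db$ by $e^{z\cdot H/\kappa}$, for a covector $z$ on the Hitchin base, turns the Dolbeault complex of $B$ into a coherent complex $\Nn$ of deformation quantization modules. Such a complex is holonomic as soon as it and its dual have no cohomology below the middle degree.

We obtain this vanishing by letting the functions of $z$ range over a Fock space. The resulting Hilbert bundle has negative scalar self-dual curvature. That of $B$ is zero, so a Bochner formula applies. The constructibility theorem of Kashiwara--Schapira \cite{KS} then gives Theorem D.

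The Bochner formula and the quaternionic Dolbeault complex on which it lives are due to Verbitsky \cite{Ve1,Ve2}. We localise it by Gaussian weights, as in the H\"ormander--Tian method of peak sections. We do not treat singular moduli spaces, and we do not construct a twistor structure on the dual $D$-module.

\subsection{Structure}

Section \ref{se infinity} proves estimates on the Hitchin metric, valid in all directions at infinity, and defines moderate branes. Section \ref{se bochner} proves the $L^2$ estimate. Section \ref{se DQ} constructs $\Nn$ and computes its dual. Section \ref{se finiteness} shows that $\Nn$ is holonomic and proves Theorem D. Section \ref{se langlands} proves Theorems B and C.

\subsection{Notation and conventions}

We work over $\CC$. The hyperk\"ahler structure is $(g,I,J,K)$, with $K=IJ$ and $\omega_J=g(J\cdot,\cdot)$. A Hermitian holomorphic bundle is \emph{hyperholomorphic} if its Chern curvature has type $(1,1)$ for all three complex structures. Categories of sheaves are derived. We choose a square root of $K_X$ to remove the half-twist in \cite{GLC}. A complex of $D$-modules on a stack is \emph{holonomic} if it has bounded holonomic cohomology on every smooth affine chart.

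\section{The Hitchin metric at infinity}\label{se infinity}

This section compares the hyperk\"ahler geometry of $M$ with the algebraic geometry of $\Mm_{\dR}$. No assumption is made on the spectral curves.

\subsection{The moduli spaces}

Let $\Mm_{\Hod}\to\mathbb{A}^1$ be the moduli space of rank $r$ bundles with fixed determinant of degree $d$, together with a stable $\lambda$-connection on the associated $G$-bundle. It is smooth and quasi-projective, with fibers $\Mm_{\Dol}$ over $0$ and $\Mm_{\dR}$ over $1$. Let $\sigma_t$ be the action of $t\in\CC^*$ that rescales the $\lambda$-connection. We use the following results of Hitchin and Simpson \cite{Hi1,Si}; see also \cite{HT}.

\begin{enumerate}[(F1)]
\item The metric $g$ is complete and $(M,I)=\Mm_{\Dol}$. The Hitchin map $h=(h_1,\dots,h_n):M\to V=\CC^n$ is proper. The $h_i$ have weights $d_i\geq2$, and Poisson commute for the weight one form $\omega_J+i\omega_K$. The generator $Y$ of $\sigma_{e^t}$ on $\Mm_{\Dol}$ is the gradient of $\mu=\frac12\|\phi\|^2_{L^2}$. It is an orthogonal projection of $(0,\phi)$, so $|Y|^2\leq2\mu$.

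\item As a complex manifold, $\Mm_{\Hod}$ is the open subset $M\times\CC$ of the twistor space, and the circle acts diagonally. The $(0,1)$-vectors are spanned by $\partial/\partial\bar\lambda$ and the vectors $v+i\lambda Jv$ with $v\in T^{0,1}_IM$.

\item The limits $\lim_{t\to0}\sigma_tp$ exist in $\Mm_{\Hod}$, and the fixed locus is projective. The quotient by $\CC^*$ of the complement of the nilpotent cone $h^{-1}(0)\subset\Mm_{\Dol}$ is a proper Deligne--Mumford stack. It contains $\Mm_{\dR}$ as the complement of the divisor $\lambda=0$.
\end{enumerate}

Let $H:\Mm_{\Hod}=M\times\CC\to V$ be the composition of the projection with $h$. By (F2), there are smooth $(0,1)$-forms $\eta_i$ on $\Mm_{\Hod}$ with
\begin{equation}\label{eq eta}
\db H_i=\lambda\,\eta_i .
\end{equation}
For real $\lambda$ the fiber has complex structure $I_\lambda=((1-\lambda^2)I+2\lambda J)/(1+\lambda^2)$. The circle action on $M$ is generated by $IY$. So an orbit $(y(\lambda),\lambda)_{\lambda>0}$ of the positive reals satisfies
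\begin{equation}\label{eq flow}
\lambda\frac{dy}{d\lambda}=-I_\lambda IY=\frac{(1-\lambda^2)Y+2\lambda KY}{1+\lambda^2}.
\end{equation}

\subsection{Growth estimates}

The first lemma is a maximum principle of the kind used to compare harmonic metrics in \cite{LM}.

\begin{lemma}\label{le harmonic}
Let $(E,\phi)$ be stable, and let $\mathsf h_t$ be the harmonic metric of $(E,e^t\phi)$, with fixed determinant. The eigenvalues of $\frac12\mathsf h_t^{-1}\partial_t\mathsf h_t$ have absolute value at most $(r-1)/2$.
\end{lemma}

\begin{proof}
We may take $t=0$. Call this trace-free self-adjoint endomorphism $\theta$, and let $\theta_1\geq\dots\geq\theta_r$ be its eigenvalues. Write $\phi=A\,dx$ in a local coordinate. Differentiating Hitchin's equation gives
\[
\nabla_{\bar x}\nabla_x\theta=[A,A^*+[A^*,\theta]].
\]
Where $\theta_k>\theta_{k+1}$, the function $S_k=\theta_1+\dots+\theta_k$ is smooth. Put $\theta_{ij}=\theta_i-\theta_j$. In a unitary eigenbasis,
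\[
\partial_x\partial_{\bar x}S_k=\sum_{i\leq k<j}\Big(\frac{|(\nabla_x\theta)_{ij}|^2+|(\nabla_x\theta)_{ji}|^2}{\theta_{ij}}+(\theta_{ij}+1)|A_{ij}|^2+(\theta_{ij}-1)|A_{ji}|^2\Big).
\]
Thus $S_k$ is subharmonic where $\theta_k-\theta_{k+1}>1$. If it is constant on such an open set, the sum of the first $k$ eigenspaces is parallel there, and the projection onto it commutes with $\phi$.

Fix $c>1$ and put $T_k=S_k-ck(r-k)/2$, so that $T_0=T_r=0$. Suppose that the maximum of $T_k(x)$ over all $k$ and $x$ is positive, and choose a $k$ where it is attained. At every maximum point of $T_k$,
\[
0\leq 2T_k-T_{k-1}-T_{k+1}=\theta_k-\theta_{k+1}-c.
\]
By the strong maximum principle the set of these points is open, so it is all of $X$. Then $(E,\phi)$ splits, contradicting stability. Hence $T_k\leq0$ for all $k$. Take $k=1$ and $k=r-1$, and let $c\to1$.
\end{proof}

\begin{lemma}\label{le growth}
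Put $R=(1+\mu)^{1/2}$. There is a constant $C$ such that, on all of $M$,
\[
|\nabla Y|_{\mathrm{op}}\leq r,\qquad |dh_i|\leq CR^{d_i-1},\qquad |dh_i(KY)|\leq CR^{d_i-1/2}.
\]
\end{lemma}

\begin{proof}
The norm of a tangent vector is the least $L^2$ norm of a cocycle $(a,\dot\phi)$ that represents it. The map $\sigma_{e^t}$ sends $(a,\dot\phi)$ to $(a,e^t\dot\phi)$. By Lemma \ref{le harmonic}, it changes norms by a factor of at most $e^{r|t|}$. Differentiating gives the bound on $\nabla Y=\Hess\mu$.

Let $\mu_0:V\to\mathbb{R}$ be defined like $\mu$, with $|\phi|^2$ replaced by the sum of the squared norms of the eigenvalues of $\phi$. It is continuous, homogeneous of weight two, and positive away from $0$. For an upper triangular matrix $A$,
\[
\tr\big([A^*,A]\operatorname{diag}(1,\dots,r)\big)=\sum_{i<j}(j-i)|A_{ij}|^2.
\]
Unitary triangularisation therefore gives $0\leq\mu-\mu_0\circ h\leq C\|[\phi,\phi^*]\|_{L^1}$. The Weitzenb\"ock formula for the holomorphic section $\phi$, combined with Hitchin's equation, gives $\|[\phi,\phi^*]\|_{L^2}\leq C\|\phi\|_{L^2}$. Hence
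\begin{equation}\label{eq osc}
0\leq\mu-\mu_0\circ h\leq CR.
\end{equation}
In particular $|h_i|\leq CR^{d_i}$. The function $R$ is Lipschitz, $h_i$ is harmonic, and $g$ is complete and Ricci flat. The Cheng--Yau gradient estimate \cite{CY} on a ball of radius $R$ gives the second bound.

Define a holomorphic vector field $\xi$ on $\Mm_{\Dol}$ by $\omega_J(\xi,\cdot)=dh_i$. Then $dh_i(KY)=i\,g(\xi,Y)=i\,\xi\mu$. Fix $y\in M$ and put $R_0=R(y)$. The complex flow of $R_0^{1-d_i}\xi$ through $y$ is a map $\gamma:\CC\to h^{-1}(h(y))$. By \eqref{eq osc}, $R$ is comparable to $R_0$ on this fiber, and $F=\mu\circ\gamma$ has oscillation at most $CR_0$. The first two bounds give $|\Delta F|\leq C$. The interior gradient estimate on a disc of radius $R_0^{1/2}$ now gives $|dF(0)|\leq CR_0^{1/2}$, which is the third bound.
\end{proof}

\subsection{The spectral curve of a large connection}

A point of $\Mm_{\dR}$ near infinity has two approximate spectral curves. One comes from (F3) and the other from its harmonic metric. They agree up to scale, as the WKB analysis of \cite{KNPS} leads one to expect. We need a uniform rate.

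\begin{proposition}\label{pr WKB}
Let $p$ range over a compact subset of $\Mm_{\Hod}$, with $\lambda=\lambda(p)$ satisfying $0<|\lambda|\leq1$. Put $y=\sigma_{1/\lambda}p\in\Mm_{\dR}=M$. Then
\[
\mu(y)\leq C|\lambda|^{-2},\qquad |(2\lambda)^{d_i}h_i(y)-H_i(p)|\leq C|\lambda|^{1/2}.
\]
\end{proposition}

\begin{proof}
Using the circle action, assume $\lambda>0$. Follow the orbit $(y(t),t)$ from $t=\lambda$ to $t=1$, and put $a(t)=t/(1+t^2)$. Since $g(Y,KY)=0$, equation \eqref{eq flow} gives
\[
\frac{d\mu}{dt}=\frac{a'}{a}|Y|^2\leq\frac{2a'}{a}\mu,\qquad
t\frac{d}{dt}\big(a^{-d_i}h_i\big)=2a^{1-d_i}\,dh_i(KY).
\]
The first formula gives $R(y(t))\leq Ct/\lambda$. By Lemma \ref{le growth}, the right side of the second is then at most $Ct^{1/2}\lambda^{1/2-d_i}$ in absolute value. Integrating and multiplying by $\lambda^{d_i}$ gives
\[
(2\lambda)^{d_i}h_i(y)=(1+\lambda^2)^{d_i}H_i(p)+O(\lambda^{1/2}).\qedhere
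\]
\end{proof}

\subsection{Moderate branes}

Let $B$ be an algebraic vector bundle on a smooth variety. Choose a smooth compactification to which $B$ extends as a vector bundle, and a smooth metric on the extension. A Hermitian metric on $B$ is \emph{moderate} if it is comparable to this one up to a power of the distance to the boundary. This is independent of the choices. It is preserved by duals, tensor products, algebraic subbundles and algebraic pullbacks.

\begin{definition}\label{de moderate}
A \emph{moderate (BBB)-brane} $(N,B)$ consists of a smooth closed connected subvariety $N\subset\Mm_{\dR}$ that is a hyperk\"ahler submanifold of $M$, and an algebraic vector bundle $B$ on $N$ with a moderate hyperholomorphic metric. We write $\dim_\CC N=2m$.
\end{definition}

For a representation $\rho$ of $G^s$ and a point $x\in X^s$, the fibers of the universal $G$-bundle at $x_1,\dots,x_s$ define the \emph{Wilson bundle} $W_{\rho,x}$. We use the same symbol on $\Loc_G(X)$ and on $\Mm_{\dR}$.

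\begin{proposition}\label{pr examples}
The metric $g$ on $T\Mm_{\dR}$ is moderate. A circle-equivariant hyperholomorphic bundle with bounded moment map, on a closed connected circle-invariant hyperk\"ahler submanifold, is a moderate (BBB)-brane. So is every Wilson bundle.
\end{proposition}

Here the moment map of an equivariant bundle is the endomorphism by which the generator of the action differs from its horizontal lift.

\begin{proof}
Take a $\CC^*$-equivariant holomorphic bundle on a closed invariant submanifold of $\Mm_{\Hod}$. It descends to the compactification (F3), so its restriction to $\lambda=1$ is algebraic by GAGA \cite{PY}. Suppose it has a continuous metric that $\sigma_t$ distorts by at most $\max(|t|,|t|^{-1})^C$. Frames at the boundary are invariant frames near $\lambda=0$, so the restricted metric is moderate.

This applies to the relative tangent bundle, because the vector field in \eqref{eq flow} has covariant derivative $-I_\lambda I\nabla Y$, which is bounded. It applies to the twistor transform \cite{KV} of an equivariant hyperholomorphic bundle with bounded moment map. Indeed, the circle action complexifies, and the generator of the positive reals differs from a horizontal vector field by $\pm i$ times the moment map.

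Wilson bundles are hyperholomorphic for the harmonic metric, and their twistor transforms come from the universal bundle on $\Mm_{\Hod}$ \cite{HH}. Their moment maps are bounded, uniformly in $x$, by Lemma \ref{le harmonic}.
\end{proof}

\begin{remark}
Twisted Dirac--Higgs bundles \cite{Hi2,FJ}, with any harmonic bundle as the twist, are also moderate when $H^0$ and $H^2$ vanish throughout the family. A partition of unity on $X$ turns an algebraic \v Cech--de Rham cocycle into a closed one-form, whose $L^2$ norm has moderate growth by Proposition \ref{pr examples}. This bounds the norm of its harmonic representative. Poincar\'e duality gives the lower bound.
\end{remark}

\section{The quaternionic Dolbeault complex}\label{se bochner}

This section proves the $L^2$ estimate through which the hyperholomorphic condition is used. Fix a brane $(N,B)$. The submanifold $N$ is complete and totally geodesic. From now on, $\db$ and the types of forms on $N$ refer to $J$.

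\subsection{The two differentials}

Let $\bar e_a$ be a local frame of $T^{0,1}N$, with dual frame $\bar e^a$. A unitary connection on a bundle, coupled to the Levi-Civita connection, defines two operators on $(0,\bullet)$-forms,
\begin{equation}\label{eq two}
\sum_a\bar e^a\wedge\nabla_{\bar e_a},\qquad \sum_a\bar e^a\wedge\nabla_{I\bar e_a}.
\end{equation}
For $B$, and for the trivial bundle, we call them $\db$ and $\delta$. For $\zeta\in\CC$, the vectors $\bar e_a+\zeta I\bar e_a$ span the $(0,1)$-space of a complex structure in the twistor family, and $\db+\zeta\delta$ is its Dolbeault operator. Since $B$ is hyperholomorphic,
\begin{equation}\label{eq anticommute}
\db^2=\delta^2=\db\delta+\delta\db=0.
\end{equation}
For a real function $\psi$, put $g_\psi=\frac12\sum_{Q\in\{1,I,J,K\}}\Hess\psi(Q\cdot,Q\cdot)$. For $u,v\in T^{0,1}N$,
\[
\db\delta\psi(u,v)=\Hess\psi(u,Iv)-\Hess\psi(v,Iu)=-g_\psi(Iu,v).
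\]
The Hessian of $\mu$ is $I$-invariant, and $\mathcal{L}_Y\omega_J=\omega_J$ says that $\Hess\mu+\Hess\mu(J\cdot,J\cdot)=g$. Hence
\begin{equation}\label{eq gmu}
g_\mu=g.
\end{equation}
If $W$ is an $I$-holomorphic function, then $\delta W=i\db W$ and $\delta\bar W=-i\db\bar W$. It follows that
\begin{equation}\label{eq W}
\db\delta W=\db\delta\bar W=0,\qquad \db\delta|W|^2=2\,\db W\wedge\delta\bar W,\qquad 0\leq g_{|W|^2}\leq C|dW|^2g.
\end{equation}

\subsection{Coefficients in a Fock space}

For $\tau>0$, let $\Ff_\tau$ be the Hilbert space of entire functions on $\CC^n$ with $\|f\|^2=(\tau/\pi)^n\int|f|^2e^{-\tau|z|^2}<\infty$. The monomials are orthogonal, and
\begin{equation}\label{eq fock}
\|z^a\|^2=a!\,\tau^{-|a|},\qquad z_i^*=\tau^{-1}\partial/\partial z_i,\qquad |f(z)|\leq\|f\|\,e^{\tau|z|^2/2}.
\end{equation}
Let $W:N\to\CC^n$ be $I$-holomorphic. Let $\varphi$ be a smooth real function such that $\psi=|W|^2/(2\tau)-\varphi$ satisfies $g_\psi\geq cg$ for some constant $c>0$. Put $\alpha=-\db\delta\psi$. Let $\Omega$ be the parallel $(2,0)$-form on $N$, with its phase chosen so that $\alpha^m\wedge\Omega^m$ is positive. On $(0,\bullet)$-forms with values in $B\otimes\Ff_\tau$, consider the norm and the maximal closed operator
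\begin{equation}\label{eq norm}
\|\beta\|^2=\int_N|\beta|^2_{g_\psi}\,e^{-\varphi}\,\alpha^m\wedge\Omega^m,\qquad D_W=\db+\sum_iz_i\,\db W_i\wedge .
\end{equation}

\begin{proposition}\label{pr bochner}
Let $q<m$. Every $\beta$ of degree $q$ in the domain of $D_W$ can be written as $\beta=D_W\beta_1+\beta_2$, with $\|\beta_1\|\leq\|\beta\|$ and $\|\beta_2\|\leq\|D_W\beta\|$.
\end{proposition}

\begin{proof}
We first work with compactly supported smooth forms that are polynomial in $z$. The connection $\nabla+\sum(z_i\db W_i-z_i^*\partial\bar W_i)-\partial\varphi$ is unitary for the metric of $B\otimes\Ff_\tau$ multiplied by $e^{-\varphi}$. Its operators \eqref{eq two} are $D=D_W$ and
\[
D'=\delta-\sum_iz_i^*\,\delta\bar W_i\wedge{}-\delta\varphi\wedge .
\]
Let $L=\alpha\wedge$. From \eqref{eq anticommute}, \eqref{eq W} and $[z_i^*,z_j]=\delta_{ij}/\tau$ we get
\begin{equation}\label{eq curvature}
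DD'+D'D=\Big(\frac1\tau\sum_i\db W_i\wedge\delta\bar W_i-\db\delta\varphi\Big)\wedge{}=-L .
\end{equation}

Let $\Lambda=L^*$. In a suitable $g_\psi$-unitary frame $\alpha=\sum_{a=1}^m\bar e^{2a-1}\wedge\bar e^{2a}$, so $[L,\Lambda]=q-m$ in degree $q$. We use Verbitsky's K\"ahler identities \cite{Ve1}
\begin{equation}\label{eq kahler}
[\Lambda,D]=D'^*,\qquad[\Lambda,D']=-D^*.
\end{equation}
We recall why they hold for the measure in \eqref{eq norm}. Since $\db\alpha=\delta\alpha=0$, both $D$ and $D'$ are highest weight vectors of weight one for the $\mathfrak{sl}_2$ generated by $L$ and $\Lambda$. The Weyl element therefore conjugates them to $\pm[\Lambda,D]$ and $\pm[\Lambda,D']$. By Weil's formula, the Weyl element is the symplectic star operator $*$ of $\alpha$, up to a sign in each degree. The Hermitian product is a constant times $\int\beta\wedge*\,\mathsf c\gamma\wedge\Omega^m$. Here $\mathsf c$ is the antilinear map given by conjugation, by $I$ and by the metric on the coefficients, and it exchanges the two operators \eqref{eq two} up to sign. Stokes' theorem gives \eqref{eq kahler} up to signs. The signs are fixed by the principal symbols, using $[L,\iota_{\bar e_b}]=\sum_a\alpha(\bar e_a,\bar e_b)\,\bar e^a\wedge$.

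The Jacobi identity, \eqref{eq curvature} and \eqref{eq kahler} give $\Delta_D=\Delta_{D'}+(m-q)$. Hence
\begin{equation}\label{eq apriori}
\|\beta\|^2\leq\|D\beta\|^2+\|D^*\beta\|^2\qquad(q<m).
\end{equation}
This extends to $\operatorname{Dom}D\cap\operatorname{Dom}D^*$ by approximation in the graph norm. As $g_\psi$ is complete, we can first cut off to compact support. Next multiply the part of degree $j$ in $z$ by $\chi(j/l)$, where $\chi$ is a fixed cutoff equal to $1$ near $0$. The commutators of this operation with $z_i$ and $z_i^*$ have norm $O(l^{-1/2})$. Finally, apply Friedrichs' lemma to the finitely many remaining components.

Now let $\beta_2$ be the component of $\beta$ orthogonal to $\ker D$. Then $D^*\beta_2=0$, so $\|\beta_2\|\leq\|D\beta\|$. By H\"ormander's Hahn--Banach argument, \eqref{eq apriori} also gives $\beta-\beta_2=D\beta_1$ with $\|\beta_1\|\leq\|\beta\|$.
\end{proof}

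\section{The quantization module of a brane}\label{se DQ}

This section attaches to $(N,B)$ a complex on the cotangent bundle of the Hitchin base. The metric on $B$ plays no part in it.

\subsection{Deformation quantization modules}

Let $T=V\times\CC^n$, with coordinates $(b,z)$. Let $\Aa$ be the sheaf $\Oo_T[[\kappa]]$, in the analytic topology, with the product
\[
f\star f'=\sum_a\frac{\kappa^{|a|}}{a!}\,\partial_b^af\;\partial_z^af'.
\]
It is a Noetherian sheaf of rings, and its coherent modules locally have finite free resolutions. We use the following results from \cite{KS}.

\begin{enumerate}[(K1)]
\item A bounded complex of soft, $\kappa$-complete modules without $\kappa$-torsion is cohomologically complete. A cohomologically complete complex is coherent if its derived reduction modulo $\kappa$ is coherent. A morphism of such complexes is an isomorphism if its reduction is \cite[1.5.7--1.5.10, Theorem 1.6.4]{KS}.

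\item The support of a coherent $\Aa[\kappa^{-1}]$-module is coisotropic, by Gabber's theorem. The module is called \emph{holonomic} if its support is Lagrangian. For two holonomic modules, $\RHom$ is a constructible complex of $\CC((\kappa))$-vector spaces \cite[Theorem 7.2.3]{KS}.
\end{enumerate}

\subsection{Construction}

Embed $N\times\CC^*$ in $\Mm_{\Hod}\times\mathbb{A}^1$ by $(y,\kappa)\mapsto(\sigma_{\kappa^2}y,\kappa)$ and take the closure. Extend the pullback of $B$ to a $\CC^*$-equivariant coherent sheaf. After equivariant blow-ups over $\kappa=0$, we obtain a smooth $\CC^*$-variety $Z$, proper over $\Mm_{\Hod}$, and an equivariant vector bundle $\Bb$ on $Z$. The divisor $Z_0=\{\kappa=0\}$ may be singular and non-reduced. Its complement is $N\times\CC^*$, where $\Bb$ is the pullback of $B$.

Pull $H$ and $\eta$ back to $Z$, so that $\db H=\kappa^2\eta$ by \eqref{eq eta}. The map $(H,\kappa):Z\to V\times\CC$ is proper, and the restriction of $H$ to $Z_0$ is algebraic. Put $\pi=H\times1:Z\times\CC^n\to T$. Writing $\Cc^{0,\bullet}$ for smooth forms, define complexes on $V$ and on $T$ by
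\[
\Ss=\Big(\varprojlim_kH_*\big(\Cc^{0,\bullet}_Z(\Bb)/\kappa^k\big),\ \db\Big),\qquad
\Nn=\Big(\varprojlim_k\pi_*\big(\Cc^{0,\bullet}_{Z\times\CC^n}(\Bb)/\kappa^k\big),\ D=\db+\kappa\sum_iz_i\eta_i\wedge\Big).
\]
A section $f$ of $\Aa$ acts on $\Nn$ by
\[
\Op(f)=\sum_a\frac{\kappa^{|a|}}{a!}\,(\partial_b^af)(H,z)\,\partial_z^a .
\]
The Leibniz rule gives $\Op(f)\Op(f')=\Op(f\star f')$. Moreover,
\[
[\db,\Op(f)]=\kappa^2\sum_i\eta_i\wedge\Op(\partial_{b_i}f),\qquad[z_i,\Op(f)]=-\kappa\Op(\partial_{b_i}f).
\]
So $\Op(f)$ commutes with $D$, and $\Nn$ is a complex of $\Aa$-modules. Define $\Nn^\vee$ in the same way from the bundle $\Bb^\vee\otimes\omega_Z$ and the differential $D^\vee=\db-\kappa\sum z_i\eta_i\wedge$. It is a complex of right modules under the transposed operators.

\begin{proposition}\label{pr DQ}
The complex $\Nn$ has coherent cohomology. There are isomorphisms
\[
\RHom_\Aa\Big(\Aa\big/\textstyle\sum_i\Aa z_i,\ \Nn\Big)\cong\Ss[-n],\qquad \RHom_\Aa(\Nn,\Aa)\cong\Nn^\vee[2m-n],
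\]
where $\Ss$ is placed on $V\times\{0\}$.
\end{proposition}

\begin{proof}
The terms of $\Ss$, $\Nn$ and $\Nn^\vee$ are fine, $\kappa$-complete and without $\kappa$-torsion, so (K1) applies. Multiplication by $\kappa$ is injective on smooth forms. Hence $\Nn/\kappa$ is the derived direct image of $\Bb|_{Z_0\times\CC^n}$ under a proper holomorphic map, and it is coherent by Grauert's theorem. This proves coherence.

The left side of the first isomorphism is the Koszul complex of $z_1,\dots,z_n$ on $\Nn$. Restriction of forms to $z=0$ maps it to $\Ss[-n]$. Modulo $\kappa$, this map is the direct image of the Koszul resolution of $Z_0\times\{0\}$, so it is an isomorphism.

For the second, recall the residue currents \cite{HL}. For a compactly supported form $\gamma$ of bidegree $(2m+n+1,2m+n)$ on $Z\times\CC^n$, the limits in
\[
\operatorname{Tr}\gamma=\sum_{j\geq0}\kappa^j\lim_{\epsilon\to0}\frac1{2\pi i}\int_{|\kappa|=\epsilon}\kappa^{-j-1}\gamma
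\]
exist. They define a $\CC[[\kappa]]$-linear functional on the $\kappa$-adic completion, which vanishes on $\db$-exact forms.

The formulas for $\star$ and $\Op$ involve only holomorphic derivatives. They therefore extend to smooth $(0,\bullet)$-forms on $T$, with $d\bar b_i$ acting as $\db\bar H_i\wedge$. This makes $\Nn$ a dg-module over $(\Cc_T^{0,\bullet}[[\kappa]],\star,\db)$. Let $\mathcal{R}$ be the complex of power series in $\kappa$ with coefficients in $(0,\bullet)$-currents on $T$. It resolves $\Aa$ as a bimodule. For $u\in\Nn$ and $v\in\Nn^\vee$, define $\langle u,v\rangle\in\mathcal{R}$ by
\[
\int_T\big(\gamma\star\langle u,v\rangle\big)\,db\,dz=\operatorname{Tr}\big(\Op(\gamma)u\wedge v\,dz\big)\qquad\text{for all test forms }\gamma .
\]
Integration by parts shows that $\int_T$ is a graded trace for $\star$. So this pairing is left $\Aa$-linear in $u$, right $\Aa$-linear in $v$, and compatible with the differentials. It gives a morphism $\Nn^\vee[2m-n]\to\RHom_\Aa(\Nn,\Aa)$. Modulo $\kappa$, this is the relative duality morphism for $Z_0\times\CC^n\to T$, where $Z_0$ has dualizing sheaf $\omega_Z|_{Z_0}$. It is an isomorphism by \cite{RRV}, and we conclude by (K1).
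\end{proof}

\section{Vanishing and finiteness}\label{se finiteness}

This section combines Propositions \ref{pr WKB}, \ref{pr bochner} and \ref{pr DQ}. Throughout, $(N,B)$ is a moderate (BBB)-brane and $(Z,\Bb)$ is any model as above.

\subsection{Detecting formal classes}

The complex $\Nn$ is formal in $\kappa$, while Proposition \ref{pr bochner} applies at actual values $\kappa\neq0$. The following lemma connects the two. Put $N_\kappa=N\times\{\kappa\}\subset Z$.

\begin{lemma}\label{le detect}
Suppose that $\Hh^q(\Nn)[\kappa^{-1}]$ has a non-zero stalk at $(b_0,0)$. Then there are $\epsilon>0$ and an integer $e\geq0$ such that, for every $k>e$, the following exist.
\begin{enumerate}[(i)]
\item Smooth $\Bb$-valued forms $u,u'$ on $\{|H-b_0|<2\epsilon\}\subset Z$, depending holomorphically on $z$ for $|z_i|<2\epsilon$. The form $u$ has degree $(0,q)$, and $Du=\kappa^ku'$.
\item Smooth $\Bb^\vee\otimes\omega_Z$-valued forms $v,v'$ on $Z\times\CC^n$, with $D^\vee v=\kappa^kv'$. They have compact support in $\{|H-b_0|\leq\epsilon/12,\ |z|\leq\epsilon/12\}$.
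\end{enumerate}
They can be chosen so that
\[
P(\kappa)=\int_{N_\kappa\times\CC^n}\frac{u\wedge v}{d\kappa}\,dz
\]
is not $O(|\kappa|^{e+1})$ as $\kappa\to0$.
\end{lemma}

\begin{proof}
Let $E$ be the stalk of $\Hh^q(\Nn)$, and let $c\in E$ be a class that is not $\kappa$-torsion. By Krull's theorem there is an $e$ with $c\notin\kappa^{e+1}E+E_{\mathrm{tors}}$. Then $\kappa^{k-e-1}c\notin\kappa^kE$, so this class is non-zero in the stalk of $\Hh^q(\Nn/\kappa^k)$.

Choose $\epsilon$ so that $c$ is represented over the polydisc of radius $2\epsilon$ about $(b_0,0)$. Reducing modulo $\kappa^k$ and applying the Dolbeault lemma in $z$ gives $u$ and $u'$.

Take a polydisc $\Delta$ about $(b_0,0)$, inside $\{|b-b_0|\leq\epsilon/12,\ |z|\leq\epsilon/12\}$, on which there is a quasi-isomorphism $\Pp\to\Nn$ from a finite complex of finite free $\Aa$-modules. The multiples of $\kappa^k$ are closed in the space of smooth forms \cite{Ma}. Hence
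\[
\Gamma(\Delta,\Pp/\kappa^k)\longrightarrow\Gamma(\Delta,\Nn/\kappa^k)
\]
is a continuous quasi-isomorphism of Fr\'echet complexes. By the open mapping theorem it is a homeomorphism on cohomology.

A limit of coboundaries in the first complex is a coboundary modulo every power of the maximal ideal $(\kappa,b-b_0,z)$. This ideal has a centralizing sequence of generators, so Krull's theorem holds for it \cite[\S4.2]{MR}. Such a limit is therefore a coboundary in the stalk. It follows that $\kappa^{k-e-1}u$ is not a limit of coboundaries in the second complex.

The Hahn--Banach theorem gives a compactly supported current $S$ on $\pi^{-1}(\Delta)$ with $\kappa^kS=0$, $D^\vee S=0$ and $S(\kappa^{k-e-1}u)\neq0$. Thus $(S,0)$ is a cocycle in the cone of $\kappa^k$ acting on compactly supported currents. Smooth forms compute the same compactly supported cohomology. So we can replace it by a smooth cocycle, which up to sign is a pair $(v',v)$ as in (ii). Its pairing with the cocycle $\kappa^{k-e-1}(u,u')$ is, up to sign,
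\[
\int\kappa^{-e-1}\,\db(u\wedge v)\,dz=\pm\lim_{t\to0}\oint_{|\kappa|=t}\kappa^{-e-1}P(\kappa)\,d\kappa ,
\]
by Stokes' theorem. This number is non-zero, which proves the last assertion.
\end{proof}

\subsection{The vanishing theorem}

\begin{theorem}\label{th vanishing}
For $q<m$, the sheaf $\Hh^q(\Nn)[\kappa^{-1}]$ vanishes in a neighbourhood of $V\times\{0\}$.
\end{theorem}

\begin{proof}
By coherence it is enough to consider a stalk at a point $(b_0,0)$. Suppose it is non-zero, and take $\epsilon$ and $e$ from Lemma \ref{le detect}. We estimate $P(\kappa)$ in terms of two parameters $A>0$ and $k>e$, to be chosen at the end. We write $F\lesssim F'$ if $F=O(|\kappa|^{-C}F')$ as $\kappa\to0$, with an exponent $C$ that is \emph{independent of $A$ and $k$}. The implied constant may depend on them.

\emph{Step 1: the weights.} Fix a small $\kappa\neq0$ and identify $N_\kappa$ with $N$. Put
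\[
w_i=(2\kappa^2)^{d_i}h_i,\qquad W=\frac{w-b_0}{\kappa},\qquad\tau=A\log\frac1{|\kappa|},\qquad\varphi=\tau|w-b_0|^2-|\kappa|^4\mu .
\]
The map $W$ is $I$-holomorphic, and
\[
\psi=\frac{|W|^2}{2\tau}-\varphi=\Big(\frac1{2\tau|\kappa|^2}-\tau\Big)|w-b_0|^2+|\kappa|^4\mu .
\]
For small $\kappa$ the first coefficient lies between $0$ and $|\kappa|^{-2}$. So $g_\psi\geq|\kappa|^4g$ by \eqref{eq gmu} and \eqref{eq W}, and Proposition \ref{pr bochner} applies.

Consider the compact set $\{|H-b_0|\leq\epsilon,\ |\kappa|\leq1\}\subset Z$. By Proposition \ref{pr WKB} with $\lambda=\kappa^2$, the functions $|\kappa|^4\mu$ and
\[
f=(w-H)/\kappa
\]
are bounded on it. By Lemma \ref{le growth}, $|dw|$ is also bounded there, so $g\lesssim g_\psi\lesssim g$. The metric $g$ and the metric of $B$ are moderate. Hence the pointwise norms and the measure $\alpha^m\wedge\Omega^m$ of \eqref{eq norm} are comparable on this set, in the sense of $\lesssim$, to those given by fixed smooth metrics on $Z$ and $\Bb$.

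\emph{Step 2: an almost closed form.} On $N_\kappa$ we have $D=\db+z\cdot\db H/\kappa=e^{z\cdot f}D_We^{-z\cdot f}$. Put $\tilde u=e^{-z\cdot f}u$ and $\tilde u'=e^{-z\cdot f}u'$, so that $D_W\tilde u=\kappa^k\tilde u'$. By Cauchy's inequalities, the coefficients of $z^a$ in $\tilde u$ and $\tilde u'$ have norm $\lesssim\epsilon^{-|a|}$, uniformly in $a$.

Let $p=\lfloor\epsilon^2\tau/9\rfloor$ and $c=\epsilon^2/18$, so that $2^{-p}=O(e^{-c\tau})$. For $|a|\leq p$, formula \eqref{eq fock} gives $\epsilon^{-|a|}\|z^a\|\leq3^{-|a|}$. Denoting degrees in $z$ by subscripts,
\[
D_W\tilde u_{\leq p}=\kappa^k\tilde u'_{\leq p}+\sum_iz_i\,\db W_i\wedge\tilde u_p .
\]
The last term has pointwise norm $\lesssim2^{-p}$ in $B\otimes\Ff_\tau$.

Let $\chi$ be a cutoff on $V$, equal to $1$ for $|b-b_0|\leq\epsilon/2$ and supported in $|b-b_0|<\epsilon$. Put $\beta=\chi(H)\,\tilde u_{\leq p}$, a compactly supported form on $N$. On the support of $\db\chi(H)$ we have $|w-b_0|\geq\epsilon/3$ for small $\kappa$, so $e^{-\varphi/2}=O(e^{-c\tau})$ there. Thus $\|\beta\|\lesssim1$ and $\|D_W\beta\|\lesssim|\kappa|^k+e^{-c\tau}$. Proposition \ref{pr bochner} gives
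\begin{equation}\label{eq split}
\beta=D_W\beta_1+\beta_2,\qquad\|\beta_1\|\lesssim1,\qquad\|\beta_2\|\lesssim|\kappa|^k+e^{-c\tau}.
\end{equation}

\emph{Step 3: the pairing.} For a form $\gamma$ with values in $B\otimes\Ff_\tau$, put
\[
\ell(\gamma)=\int_{N_\kappa\times\CC^n}\frac{e^{z\cdot f}\gamma\wedge v}{d\kappa}\,dz,
\]
and define $\ell'$ in the same way from $v'$. Integration by parts gives $\ell(D_W\gamma)=\pm\kappa^k\ell'(\gamma)$. On the supports of $v$ and $v'$ we have $|z|\leq\epsilon/12$ and $|w-b_0|\leq\epsilon/6$, so $|z|^2+|w-b_0|^2\leq c$. By \eqref{eq fock} and the Cauchy--Schwarz inequality, $\ell$ and $\ell'$ have norm $\lesssim e^{c\tau/2}$.

On these supports, $\tilde u-\beta$ is a Taylor remainder of size $\lesssim2^{-p}$. So $|P(\kappa)-\ell(\beta)|\lesssim e^{-c\tau}$. Together with \eqref{eq split}, this gives
\[
|P(\kappa)|\lesssim e^{-c\tau/2}+|\kappa|^ke^{c\tau/2}=|\kappa|^{cA/2}+|\kappa|^{k-cA/2}.
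\]
Choose first $A$ and then $k$ large. Then $P(\kappa)=O(|\kappa|^{e+1})$, contradicting Lemma \ref{le detect}.
\end{proof}

\begin{corollary}\label{co holonomic}
Near $V\times\{0\}$, the cohomology sheaves of $\Nn[\kappa^{-1}]$ are holonomic. The complex $\Ss[\kappa^{-1}]$ is constructible over $\CC((\kappa))$.
\end{corollary}

\begin{proof}
The metric that $g$ induces on $\omega_N$ is flat and moderate, so $(N,B^\vee\otimes\omega_N)$ is a moderate brane. After the substitution $z\mapsto-z$, Theorem \ref{th vanishing} applies to $\Nn^\vee$ as well. By Proposition \ref{pr DQ}, near $V\times\{0\}$ the complex $\Nn[\kappa^{-1}]$ lies in degrees $\geq m$, and its dual lies in degrees $\geq n-m$.

Take a general point of an irreducible component of the support of $\Nn[\kappa^{-1}]$, of codimension $c$ in $T$. Near it, each module $\Hh^j(\Nn)/\text{torsion}$ is zero or has a Cohen--Macaulay reduction of codimension $c$. In the second case, Nakayama's lemma shows that its dual is a non-zero torsion-free module in degree $c$. This happens for some $j\geq m$, and then the dual of $\Nn[\kappa^{-1}]$ has cohomology in degree $c-j$. Hence $c-j\geq n-m$, and so $c\geq n$. By (K2), the support is Lagrangian.

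The module $(\Aa/\sum\Aa z_i)[\kappa^{-1}]$ is also holonomic. The second statement follows from (K2) and Proposition \ref{pr DQ}.
\end{proof}

\subsection{Coherent cohomology}

\begin{theorem}\label{th finite}
For every moderate (BBB)-brane $(N,B)$, the algebraic cohomology groups $H^j(N,B)$ are finite dimensional.
\end{theorem}

\begin{proof}
The algebraic cohomology $H^j(Z,\Bb)$ is a graded $\CC[\kappa]$-module, and $H^j(N,B)$ is the colimit of its graded pieces $H^j(Z,\Bb)_a$ under multiplication by $\kappa$. We need two facts.

First, each graded piece is finite dimensional. Push $\Bb$ forward to $\Mm_{\Hod}$ and use the Bia\l ynicki-Birula stratification given by (F3), as in \cite{Te}. The local cohomology along a stratum is filtered by the cohomology, on a projective fixed component, of a coherent complex tensored with the symmetric algebra of a bundle of positive weights. So it is finite dimensional in each weight.

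Second, the map $H^j(Z,\Bb/\kappa^k)\to\Hh^j(\Ss/\kappa^k)_0$ to the stalk at the origin is injective. Let $U\subset V$ be a ball about $0$. Averaging over the circle splits off each weight subcomplex of $\Gamma(U,\Ss/\kappa^k)$. It is enough to see that these subcomplexes compute the graded pieces of $H^j(Z,\Bb/\kappa^k)$. For $k=1$ this follows from relative GAGA for $Z_0\to V$, since the weights on $V$ are positive. The general case follows by the five lemma.

By Corollary \ref{co holonomic}, the stalk $\Hh^j(\Ss)_0[\kappa^{-1}]$ has finite dimension $l$ over $\CC((\kappa))$. Take classes $c_0,\dots,c_l\in H^j(Z,\Bb)_a$ with $a\geq1$. They satisfy a non-trivial relation $\sum f_i(\kappa)c_i=0$ in $\Hh^j(\Ss)_0$, with $f_i\in\CC[[\kappa]]$. Choose $p$ such that the coefficients $f_{i,p}$ of $\kappa^p$ are not all zero, and put $c=\sum f_{i,p}c_i$.

By the second fact, the relation holds in $H^j(Z,\Bb/\kappa^{a+p})$. Its component of weight $a+p$ says that $\kappa^pc$ vanishes there. Hence $\kappa^pc\in\kappa^{a+p}H^j(Z,\Bb)_0$. Thus any $l+1$ elements of $H^j(N,B)$ are linearly dependent modulo the image of $H^j(Z,\Bb)_0$, and
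\[
\dim H^j(N,B)\leq l+\dim H^j(Z,\Bb)_0<\infty.\qedhere
\]
\end{proof}

\section{Integral branes and geometric Langlands}\label{se langlands}

This section gives a criterion for holonomicity on the spectral side of \eqref{eq GLC} and applies it to moderate branes. The component $\Loc^d=\Loc_G^d(X)$ is the quotient of $\Mm_{\dR}$ by the $r$-torsion of the Jacobian. It is a smooth Deligne--Mumford stack, and $\QCoh(\Loc^d)$ is a direct factor of the right side of \eqref{eq GLC}.

\subsection{Integral branes}

For a representation $\rho$ of $G^s$, the Wilson bundles form a bundle $\Ww_\rho$ on $X^s\times\Loc^d$, with a flat connection along $X^s$. Define
\begin{align*}
\Phi_\rho&:\DMod(X^s)\to\QCoh(\Loc^d),&\Phi_\rho(\Kk)&=R\Gamma_{\dR}(X^s,\Ww_\rho\otimes\Kk),\\
\Xi_\rho&:\QCoh(\Loc^d)\to\DMod(X^s),&\Xi_\rho(\Gg)&=R\Gamma(\Loc^d,\Ww_\rho^\vee\otimes\Gg).
\end{align*}
Up to a shift, $\Xi_\rho$ is right adjoint to $\Phi_\rho$. It commutes with colimits, so $\Phi_\rho$ sends coherent $D$-modules to perfect complexes.

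\begin{definition}
An \emph{integral brane} is a complex $\Phi_\rho(\Kk)$, where $\Kk$ is a holonomic $D$-module on $X^s$ and $s\geq1$.
\end{definition}

For $s=1$ and a flat bundle $\Kk$, this is the value of the de Rham functor of \cite[\S5.1]{FH}. We use two results from geometric Langlands theory.

\begin{enumerate}[(L1)]
\item The localization functor $\Rep(G)_{\mathrm{Ran}}\to\QCoh(\Loc_G(X))$ has a continuous fully faithful right adjoint. This is due to Gaitsgory and Lurie; see \cite[\S4.3]{Ga} and \cite[part IV]{GLC}.

\item The equivalence $\LL$ intertwines the Hecke functors with tensoring by the universal bundles. It sends the vacuum Poincar\'e sheaf to $\Oo$, and the first Whittaker coefficient corresponds to $R\Gamma$ \cite[part I, \S1]{GLC}.
\end{enumerate}

The category $\Rep(G)_{\mathrm{Ran}}$ is a colimit of categories $\Rep(G^{s'})\otimes\DMod(X^s)$, along functors with continuous right adjoints. So (L1) implies that every $\Gg\in\QCoh(\Loc^d)$ is a colimit of direct sums of shifts of the objects $\Phi_\rho\Xi_\rho(\Gg)$.

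\subsection{A criterion for holonomicity}

The next result is a spectral version of Bernstein's criterion for holonomicity in terms of fibers.

\begin{proposition}\label{pr criterion}
For $\Gg\in\Perf(\Loc^d)$, the following are equivalent.
\begin{enumerate}[(a)]
\item $H^\bullet(\Loc^d,\Gg\otimes W_{\rho,x})$ is finite dimensional for every Wilson bundle.
\item $\Gg$ lies in the thick subcategory generated by the integral branes.
\item $\LL^{-1}(\Gg)$ is holonomic.
\end{enumerate}
\end{proposition}

\begin{proof}
(a)$\Rightarrow$(b). Put $\Xi=\Xi_\rho(\Gg)$. It is a bounded complex of quasi-coherent $D$-modules on $X^s$. By base change, its derived fibers at closed points are finite dimensional.

The same holds at any scheme point $\xi$. Indeed, all our data and the closure of $\xi$ are defined over a countable algebraically closed subfield $F\subset\CC$. This closure has a complex point that is generic over $F$. The fibers at that point and at $\xi$ are extensions of scalars of the same complex.

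The filtration by codimension of support expresses $\Xi$ as a finite extension of direct sums of local cohomology complexes $R\Gamma_\xi(\Xi)$. By Kashiwara's equivalence, each cohomology module of $R\Gamma_\xi(\Xi)$ is the direct image of a finite dimensional vector space with flat connection over the residue field of $\xi$. Spreading out the connection shows that this module is a filtered colimit of holonomic modules.

So $\Xi$ is generated under colimits and shifts by holonomic modules. By (L1), $\Gg$ is generated in the same way by integral branes. These are compact, and so is $\Gg$. The Thomason--Neeman theorem gives (b).

(b)$\Rightarrow$(c). The vacuum Poincar\'e sheaf is a $!$-direct image of an exponential $D$-module from a stack of finite type, so it is holonomic. By (L2), $\LL^{-1}\Phi_\rho(\Kk)$ is a direct summand of its Hecke transform, tensored with $\Kk$ and integrated over $X^s$. These operations preserve holonomicity, as do cones and direct summands.

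(c)$\Rightarrow$(a). By (L2), the group in (a) is the first Whittaker coefficient of a Hecke transform of $\LL^{-1}(\Gg)$. This is the de Rham cohomology of a holonomic complex on the quotient of a scheme of finite type by a unipotent group. It is therefore finite dimensional.
\end{proof}

\subsection{The dual of a (BBB)-brane}

\begin{theorem}\label{th main}
Let $(N,B)$ be a moderate (BBB)-brane. Then $\varpi_*B$ lies in the thick subcategory generated by the integral branes, and $\LL^{-1}(\varpi_*B)$ is a holonomic complex on $\Bun_{SL_r}(X)$.
\end{theorem}

\begin{proof}
By Proposition \ref{pr examples}, $(N,B\otimes W_{\rho,x}|_N)$ is a moderate (BBB)-brane. The projection formula and Theorem \ref{th finite} show that
\[
H^\bullet(\Loc^d,\varpi_*B\otimes W_{\rho,x})=H^\bullet(N,B\otimes W_{\rho,x})
\]
is finite dimensional. Now apply Proposition \ref{pr criterion}.
\end{proof}

Any sheaf $\Gg$ on $\Loc^d$ is a direct summand of $\varpi_*\varpi^*\Gg$. So the theorem also applies to moderate branes defined on the orbifold $\Loc^d$ itself, and to finite complexes of them. We end by showing that the growth condition cannot be dropped.

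\begin{proposition}\label{pr sharp}
There is an algebraic line bundle $\Theta$ on $\Mm_{\dR}$ that admits a hyperholomorphic metric, such that $\LL^{-1}(\varpi_*\Theta)$ is not holonomic.
\end{proposition}

\begin{proof}
Let $\Theta$ be a power of the determinant line bundle on $\Mm_{\Hod}$ that is ample on $\Mm_{\Dol}$. It is $\CC^*$-equivariant. Its first Chern class is proportional to that of the hyperholomorphic line bundle of Haydys and Hitchin \cite{Hi4}. The manifold $(M,J)$ is Stein. So after passing to a further power, $\Theta|_{\Mm_{\dR}}$ is analytically isomorphic to a hyperholomorphic line bundle.

The canonical bundle of $\Mm_{\Dol}$ is trivial, so relative Kodaira vanishing for $h$ gives $H^{>0}(\Mm_{\Dol},\Theta)=0$. Multiplication by $\lambda$ is therefore surjective on $H^1(\Mm_{\Hod},\Theta)$. The graded pieces of this module are finite dimensional, as in the proof of Theorem \ref{th finite}, so $\lambda$ is bijective in large weights.

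Thus every section on $\Mm_{\Dol}$ of large weight lifts to $\Mm_{\Hod}$. The sheaf $h_*\Theta$ has positive rank on $V$, so there are non-zero sections in infinitely many weights. Hence $H^0(\Mm_{\dR},\Theta)$ is infinite dimensional, and condition (a) of Proposition \ref{pr criterion} fails.
\end{proof}

\end{document}
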